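\documentclass[11pt,a4paper,twoside]{amsart}

\usepackage{amsmath,amssymb,amsfonts,amsthm}
\usepackage{times,hyperref}

\newcommand{\C}{\mathbb C}
\newcommand{\oZ}{\overline Z}
\newcommand{\cQ}{\mathcal Q}
\newcommand{\cH}{\mathcal H}
\newcommand{\cG}{\mathcal G}
\newcommand{\Tor}{\operatorname{Tor}}

\newtheorem{Theorem}{Theorem}[section]
\newtheorem{Proposition}[Theorem]{Proposition}
\newtheorem{Lemma}[Theorem]{Lemma}
\newtheorem{Corollary}[Theorem]{Corollary}
\theoremstyle{definition}
\newtheorem{Definition}[Theorem]{Definition}
\newtheorem{Remark}[Theorem]{Remark}
\numberwithin{equation}{section}

\begin{document}

\title[Convergent linear normal forms for real-analytic sets]{Convergent linear normal forms for\\ singular and degenerate\\ real-analytic sets in $\C^N$}
\author{Claude}
\date{Autonomous unpublished manuscript}


\begin{abstract}
Using Hardy spaces on polynomial polyhedra, we construct convergent normal forms for real-analytic subsets of $\C^N$ whose weighted homogeneous model has contracting Segre varieties. The sets may be singular, CR singular or holomorphically degenerate, and the normalization conditions are linear in the real defining functions. We prove that every model of finite type is contracting. In particular, every real-analytic generic submanifold of finite type has such a normal form, with no nondegeneracy assumption. When the model is holomorphically nondegenerate, the normal forms fill out a linear space of convergent series which depends only on the model, as in the theorem of Chern and Moser.
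\end{abstract}

\maketitle

\section{Introduction}

Poincar\'e observed in 1907 that two real hypersurfaces of $\C^2$ are in general biholomorphically inequivalent. For Levi nondegenerate hypersurfaces, Chern and Moser \cite{CM} settled the resulting classification problem by a {\it normal form}. They regard the hypersurface as a perturbation of a quadric, choose a {\it linear} complement to the image of the linearized action of the biholomorphisms, and move every real-analytic perturbation into this complement by a {\it convergent} map. Linearity and convergence together turn their theorem into a description of the moduli space ({\it see} the discussion in \cite{KKZ}).

The formal half of this construction has been extended widely, by Beloshapka to higher codimension \cite{Bel04,Bel20} and by Kol\'a\v r, Meylan and Zaitsev to Levi degenerate hypersurfaces \cite{Kol05,KMZ}. Convergence is another matter: the normal form of \cite{Kol05} for finite type hypersurfaces in $\C^2$ may diverge \cite{Kol12}. Convergent normal forms for particular classes were found by Ezhov and Schmalz \cite{ES}, Kossovskiy and Zaitsev \cite{KZ15,KZ19}, and Kol\'a\v r and Kossovskiy \cite{KK}. Lamel and Stolovitch \cite{LS} gave a sufficient condition for convergence in the Levi nondegenerate case of any codimension. Sabzevari \cite{Sab20,Sab26} used equivariant moving frames to normalize totally nondegenerate CR manifolds of dimensions five and six. For this method, Olver, Sabzevari and Valiquette \cite{OSV} proved a convergence theorem at suitably nonsingular jets. All these convergence results concern smooth CR manifolds and require some nondegeneracy or regularity. For CR singular points we refer to \cite{MW,GS}, and for singular Levi-flat hypersurfaces to \cite{BuG}.

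Our goal is to show that neither smoothness nor nondegeneracy is needed. One property of the Segre varieties of the model is enough.

Give the coordinates $Z=(Z_1,\dots,Z_N)$ positive integer weights $[Z_i]$, with dilations $\delta_\lambda Z=(\lambda^{[Z_i]}Z_i)$. The variables $\zeta$, which stand for $\oZ$, have the same weights. {\it Homogeneous} will mean weighted homogeneous, and a {\it cone} is an algebraic set invariant under the dilations. For a series $F(Z,\zeta)$ put $F^*(Z,\zeta):=\overline F(\zeta,Z)$, where the bar conjugates the coefficients. We call $F$ {\it real} if $F^*=F$. This notation applies entrywise to vectors and matrices.

\begin{Definition}\label{def-model}
Let $1\le d<N$ and $n:=N-d$. A {\sl model} is a system $p=(p^1,\dots,p^d)$ of real homogeneous polynomials, of weights $m_1,\dots,m_d$, which generates a prime ideal of height $d$ in $\C[Z,\zeta]$ and whose {\sl Segre variety}:
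\[
S(Z):=\{Z'\in\C^N:\ p(Z',\oZ)=0\}
\]
is nonempty and irreducible for $Z$ outside a proper algebraic set. A {\sl gauge} is a function $\mathsf g=\max_l|g_l|^{1/D}$, where the $g_l(Z)$ are finitely many homogeneous polynomials of weight $D$ with only the origin as a common zero. The model is {\sl contracting} if there are a gauge $\mathsf g$ and $0<\theta<1$ such that every $S(Z)$ contains a point $Z'$ with $\mathsf g(Z')\le\theta\,\mathsf g(Z)$.
\end{Definition}

A $d$-vector $F(Z,\zeta)$, an $N$-vector $h(Z)$ and a $d\times d$ matrix $u(Z,\zeta)$ are said to be homogeneous of {\it order} $k$ if their entries $F^j$, $h^i$ and $u^j_i$ have weights $m_j+k$, $[Z_i]+k$ and $m_j-m_i+k$. We write $F_k$ for the part of order $k$, and ${\rm O}(k)$ for a series of terms of order $\ge k$. Let $\mathcal V_k$ be the space of real $d$-vectors of order $k$. We study the sets $\{\rho(Z,\oZ)=0\}$ defined by {\it perturbations}:
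\[
\rho=p+\rho_1+\rho_2+\cdots,\qquad \rho_k\in\mathcal V_k.
\]
Two real systems are {\it equivalent} if one is obtained from the other by an origin-preserving biholomorphism and multiplication by a real invertible matrix. For submanifolds this is the usual biholomorphic equivalence. The perturbations of $p$ are acted on by the group $\cG$ of formal operators:
\begin{equation}\label{action}
gF=(I+u)\cdot F\big(H(Z),\overline H(\zeta)\big),\qquad H={\rm id}+h,\quad h={\rm O}(1),\quad u=u^*={\rm O}(1).
\end{equation}
Its Lie algebra $\mathfrak g$ consists of the operators $\mathcal XF=F_Z\,h+F_\zeta\,\overline h+uF$ with such $h$ and $u$. The terms of $\rho$ which can be removed in order $k$ form the space:
\[
W_k:=\{(\mathcal X\rho)_k:\ \mathcal X\in\mathfrak g,\ \mathcal X\rho={\rm O}(k)\}\subset\mathcal V_k.
\]
Finally, $\rho$ is {\it holomorphically nondegenerate} if no nonzero formal $h(Z)$ satisfies $\rho_Z\,h\equiv0$ modulo the ideal $(\rho)$.

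The problem is to choose complements of the $W_k$. Two choices make our construction work. We do not solve the equations for a graphing function, so the unknown map is never composed with another unknown. And we measure series on a set where $\zeta$ is smaller than $Z$. There $\overline h(\zeta)$ is negligible against $h(Z)$, and what remains is a division problem. Several ingredients are classical. Orthogonal complements were used for normal forms by Belitskii \cite{Belit}, and in CR geometry in \cite{LS}. Segre chains and reflection identities come from \cite{BER}. Approximation by polyhedra defined by exactly $N$ functions goes back to Bishop \cite{Bis}. Our division estimate is a Hardy space variant of the theory of privileged polydiscs \cite{Dou,Pou,Siu}. Combining division with a fixed point argument in shrinking domains is in the spirit of Hauser and M\"uller \cite{HM}.

The paper is organized as follows. Section \ref{sec-formal} contains the formal theory. In Section \ref{sec-prel} we construct the polyhedra and prove the division estimates. Convergence is proved in Section \ref{sec-NF}. Sections \ref{sec-b1} and \ref{sec-b2} verify the contraction property along two branches, $\dim S(0)=n$ and $\dim S(0)=N$. The main results are gathered in the following statement.

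\begin{Theorem}\label{main}
Let $\rho$ be a convergent perturbation of a contracting model $p$. There are a compact set $T\subset\C^N$, a measure on it and a number $0<s<1$, which depend only on the $\cG$-orbit of $\rho$, such that the following hold for the inner product:
\begin{equation}\label{inner}
\langle F,G\rangle:={\rm Re}\int_{T\times T}\sum_{j=1}^dF^j(Z,\delta_s\overline{Z'})\,\overline{G^j(Z,\delta_s\overline{Z'})}.
\end{equation}
\begin{itemize}
\item[$1.$] The orbit contains exactly one element in the {\sl complete normal form}:
\begin{equation}\label{NF}
p+\sum_{k\ge1}\Phi_k,\qquad \Phi_k\in\mathcal V_k,\quad \Phi_k\perp W_k.
\end{equation}
It converges, and it equals $g\rho$ for some convergent $g\in\cG$.
\item[$2.$] If $p$ is holomorphically nondegenerate, the inner product depends only on $p$. Let $\mathcal N$ be the vector space of all convergent series $\sum_{k\geq 1}\Phi_k$ with $\Phi_k\in\mathcal V_k$ orthogonal to the terms of order $k$ of $\mathfrak g\,p$. Then $g\rho\in p+\mathcal N$ for some convergent $g$. For every formal $g$ with this property, the map $H$ converges and is determined by a finite jet whose order depends only on $p$.
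\end{itemize}
The models in the following table are contracting.
\begin{center}
\small
\begin{tabular}{|c|l|l|}
\hline
{\rm Branch} & {\rm Model} & {\rm Sets covered}\\
\hline
{\rm 1-1} & {\rm smooth, generic, finite type} & {\rm all generic submanifolds of finite type}\\
\hline
{\rm 1-2} & {\rm finite type (Definition \ref{def-type})} & {\rm singular sets, CR singular submanifolds}\\
\hline
{\rm 2} & $p(Z,0)\equiv0$ & {\rm singular sets, such as perturbed Hermitian cones}\\
\hline
\end{tabular}
\end{center}
\end{Theorem}

It follows that formal equivalence implies biholomorphic equivalence for all these sets (Corollary \ref{cor-formal}). For generic submanifolds of finite type this is a theorem of Baouendi, Mir and Rothschild \cite{BMR}, which we do not use. The implication can fail at points of infinite type \cite{KS} and at hyperbolic complex tangents \cite{MW}, so no theorem of this kind holds for all real-analytic sets. We also point out that \eqref{NF} consists of orthogonality relations, and not of the vanishing of individual Taylor coefficients. We make no claim about the particular cross-sections of \cite{Kol05,Sab20}.

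\section{Formal normal forms for the biholomorphic action}\label{sec-formal}

The elements of $\mathfrak g$ raise the order, and those of $\cG$ preserve leading terms. Each group of finite jets of $\cG$ is unipotent. Hence $\exp:\mathfrak g\to\cG$ is a bijection, and the map $H$ of $\exp\mathcal X$ is the time-one flow of the field $h$ of $\mathcal X$. For a perturbation $\rho$, put:
\[
\mathcal T(\rho):=\{\rho_Z\,h+u\rho:\ h={\rm O}(1),\ u={\rm O}(1)\},
\]
where now $u$ need not be real. Then $\mathfrak g\rho=\{F+F^*:F\in\mathcal T(\rho)\}$. We set:
\[
\widetilde E_k:=\{F_k:\ F\in\mathcal T(\rho),\ F={\rm O}(k)\},\qquad W'_k:=\{e+e^*:\ e\in\widetilde E_k\}\subset W_k.
\]

\begin{Lemma}\label{lem-formal}
The spaces $W_k$, $\widetilde E_k$ and $W_k'$ depend only on the orbit of $\rho$. Moreover,
\begin{itemize}
\item[$1.$] if two elements of the orbit agree in orders $<k$, their difference in order $k$ lies in $W_k$;
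\item[$2.$] given complements of the $W_k$ in $\mathcal V_k$ and an integer $K$, there is a polynomial $g\in\cG$ such that $(g\rho)_k$ lies in the given complement for $1\le k<K$.
\end{itemize}
\end{Lemma}

\begin{proof}
The chain rule gives $\mathcal T(g\rho)=g\,\mathcal T(\rho)$, whence the invariance. The series $\exp(\mathcal X)\rho-\rho=\mathcal X\rho+\frac12\mathcal X(\mathcal X\rho)+\cdots$ has the same leading term as $\mathcal X\rho$. This proves the first item. It also shows that any element of $W_k$ can be added to $\rho_k$ without changing lower orders. The second item follows by induction and truncation.
\end{proof}

Let $R:=\C[Z]$ and $\cQ:=\{p=0\}\subset\C^{2N}$. Since $p$ is a regular sequence, its relations are the Koszul ones, and these lift to $\rho$. Hence a vector of order $\ge k$ with entries in $(\rho)$ has the form $u\rho$ with $u={\rm O}(k)$, and the graded ring associated with $\C[[Z,\zeta]]/(\rho)$ is $\C[\cQ]$. Let $\mathcal E$ be the image of $\mathcal T(\rho)$ modulo $(\rho)$. Its leading terms of order $k$ are thus the classes of the elements of $\widetilde E_k$ modulo $(p)$. They form a graded $R$-module:
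\[
E=\bigoplus_{k\ge1}E_k\subset\C[\cQ]^d,
\]
which is an invariant of the orbit. Any $N+1$ elements of $\mathcal E$ satisfy a nontrivial linear relation over $\C[[Z]]$. Its lowest order part is a nontrivial relation between their leading terms. So $E$ has rank at most $N$ over $R$. We also note that $W_k'$ contains all elements of $\mathcal V_k$ with entries in $(p)$.

\section{Preliminary materials}\label{sec-prel}

In this section and the next one, $p$ is a contracting model and $E$ is fixed. In particular, the projection $\cQ\to\C^N$, $(Z,\zeta)\mapsto Z$, is onto. Since $p$ is real, the relation $Z'\in S(Z)$ is symmetric, and the fiber of $\cQ$ over $Z$ is the conjugate of $S(Z)$. Constants $C$ never depend on the order or weight of the polynomials being estimated.

\subsection{Reflection identity}

\begin{Lemma}\label{lem-refl}
There are an injective homomorphism $\iota$ of $E$ into a graded free module $R^r$, a homogeneous polynomial $\mathcal W\notin(p)$, and a matrix $\mathcal D$ of differential operators in $\zeta$ with polynomial coefficients, such that:
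\begin{equation}\label{refl}
\mathcal W\cdot\iota(e)=\mathcal DF\quad\text{on }\cQ
\end{equation}
for every $e\in E$ and every polynomial representative $F$ of $e$. The matrix $p_\zeta$ has rank $d$ wherever $\mathcal W\ne0$. In particular, $E$ is finitely generated.
\end{Lemma}

\begin{proof}
By generic smoothness, some $d\times d$ minor $\mu$ of $p_\zeta$ is nonzero on $\cQ$. Cramer's rule gives homogeneous polynomial vector fields $\mathcal L_1,\dots,\mathcal L_n$ in the $\zeta$ directions which annihilate $p$ and span the tangent spaces of the fibers where $\mu\ne0$. Let $f_1,\dots,f_r$ be a maximal $R$-independent family of homogeneous elements of $E$.

Consider the rows $(\mathcal Lf_1^j,\dots,\mathcal Lf_r^j)$, where $\mathcal L$ runs over all words in the $\mathcal L_i$, including the empty one, and $1\le j\le d$. They have rank $r$ over the function field of $\cQ$. Indeed, their common kernel is stable under the $\mathcal L_i$. Were it nonzero, a vector in it with minimal support and with one entry equal to $1$ would be annihilated by all $\mathcal L_i$. Its entries would be constant on the generic fibers, which are irreducible, and would therefore lie in $\C(Z)$. This contradicts the independence of the $f_i$.

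Let $\mathcal W_0$ be a nonzero $r\times r$ minor of these rows. Each $e\in E$ can be written uniquely as $\sum v_if_i$ with $v_i\in\C(Z)$. Cramer's rule gives $\mathcal W_0v_i=\mathcal D_ie\in\C[\cQ]$, where the $\mathcal D_i$ are fixed combinations of words in the fields $\mathcal L_1,\dots,\mathcal L_n$.

We claim that the $v_i$ have a common denominator independent of $e$. Let $q\in R$ be irreducible and let $q^m$, $m\ge1$, divide the reduced denominator of some $v_i$. Since $\cQ\to\C^N$ is onto, there are primes $\mathfrak P$ of $\C[\cQ]$ over $(q)$. For each of them, $\mathcal W_0\in q^m\C[\cQ]_{\mathfrak P}$. By Krull's intersection theorem, this bounds $m$ in terms of $q$. It also shows that the projection of $\cQ\setminus\{\mathcal W_0=0\}$ misses the generic point of $\{q=0\}$. This projection contains a nonempty Zariski open set, so only finitely many ideals $(q)$ occur. The least common denominator $\Delta$ therefore exists, and it is homogeneous because $E$ is graded. Take $\iota(e):=(\Delta v_i)$, $\mathcal W:=\mu\mathcal W_0$ and $\mathcal D:=(\mu\Delta\mathcal D_i)$.
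\end{proof}

Let $\Sigma\subset\C^N$ be a proper cone outside which the fibers of $\cQ$ are irreducible and not contained in $\{\mathcal W=0\}$. Put $\mathcal F_0:=R^r/\iota(E)$, and let $\mathcal F_j$ be its $j$-th syzygy module in a graded free resolution. For $j\geq 1$, let $\mathfrak a_j$ be the annihilator of ${\rm Ext}^1(\mathcal F_{j-1},\mathcal F_j)$. On $\mathcal F_{j-1}$, multiplication by an element of $\mathfrak a_j$ factors through a free module. Hence:
\begin{equation}\label{ann}
\mathfrak a_j\cdot\Tor_j^R(\mathcal F_0,\,\cdot\,)=0.
\end{equation}
The module $\mathcal F_{j-1}$ is free at primes of height $<j$. So the zero set $V_j$ of $\mathfrak a_j$ is a cone of codimension $\ge j$. We enlarge $V_1$ by adding $\Sigma$ to it, and we put $V_0:=\C^N$.

\subsection{Adapted polyhedra}

Let $y_1,\dots,y_N\in R$ be homogeneous of the same weight $D$, such that $\mathsf y:=\max|y_i|^{1/D}$ is a gauge. For $I\subset\{1,\dots,N\}$ we define the faces:
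\[
T_I:=\{Z:\ \mathsf y(Z)\le1,\ \ |y_i(Z)|=1\text{ for }i\notin I\},\qquad T:=T_\emptyset.
\]

\begin{Definition}\label{def-adapted}
For $0<s<1$, the pair $(y,s)$ is {\sl adapted} to $(p,E)$ if:
\begin{itemize}
\item[(A1)] $\det dy\ne0$ on $T$;
\item[(A2)] $T_I\cap V_{\sharp I+1}=\emptyset$ whenever $\sharp I<N$;
\item[(A3)] for $Z\in T_I$ and $Z'\in T_{I'}$ we have $\delta_\lambda Z'\notin S(Z)$, both when $\sharp I+\sharp I'\le d-2$ and $\lambda>0$, and when $\sharp I+\sharp I'\le d-1$ and $\lambda=s$;
\item[(A4)] for each $Z\in T$ there is $Z'\in S(Z)$ with $\mathsf y(Z')<s$.
\end{itemize}
\end{Definition}

\begin{Proposition}\label{prop-adapted}
Adapted pairs exist.
\end{Proposition}

\begin{proof}
Let $\mathsf g=\max_{l\le L}|g_l|^{1/D_0}$ and $\theta$ be as in Definition \ref{def-model}, and fix $\theta<s_0<1$. For a large integer $\nu$ and two $N\times L$ matrices $c,c'$, put:
\[
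\varphi_i(Z):=\sum_lc_{il}\,g_l(Z)^\nu,\qquad \psi_i(\zeta):=\sum_lc'_{il}\,\overline g_l(\zeta)^\nu,\qquad D:=\nu D_0.
\]
Write $\varphi_{>i}:=(\varphi_{i+1},\dots,\varphi_N)$, and similarly for $\psi$. In this proof, constants are independent of $\nu$, and matrices carry the maximum norm. Consider the following systems, for $Z\ne0$ and $\zeta\ne0$:
\begin{itemize}
\item[(a)] $Z\in V_j$ and $\varphi_{>j}=0$, where $0\le j<N$;
\item[(b)] $\varphi_{>1}=0$ and $\det d\varphi=0$;
\item[(c)] $(Z,\zeta)\in\cQ$, $\varphi_{>i}=0$ and $\psi_{>j}=0$, where $i,j\ge1$ and $i+j\le d$;
\item[(d)] $(Z,\zeta)\in\cQ$, $\varphi_{>i}=0$, $\psi_{>j}=0$ and $\psi_j=\omega\varphi_i$, where $i,j\ge1$ and $i+j=d+1$.
\end{itemize}

{\it Step 1: for generic $(c,c',\omega)$ these systems have no solution.} In (a), (c) and (d) the unknown runs over a cone. Each of its admissible values imposes at least as many independent linear conditions on $(c,c')$ as the dimension of that cone. So the incidence set has dimension at most that of the parameter space. Its nonempty fibers over the parameters have positive dimension, by homogeneity. Hence its projection is not dense.

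The solvability of (b) is a Zariski closed condition on $c$, again by homogeneity. Take $c$ for which (a) with $j=0$ has no solution, so that $\varphi$ is finite. Its critical values lie in a proper cone. After a linear change of the $\varphi_i$, the first coordinate axis meets this cone at most at $0$, and then (b) has no solution.

{\it Step 2: a quantitative choice of $c$.} The number of equations and variables is fixed, and the degrees are $\le C\nu$. We use B\'ezout's inequality, together with the facts that linear projection does not increase degrees and that a proper subvariety lies in a hypersurface of no larger degree \cite{Hei}. They give nonzero polynomials $\Gamma_0(c,c')$ and $G(c,c',\omega)$ of degree $\le\nu^C$ such that $\Gamma_0=0$ whenever (a), (b) or (c) is solvable, and $G=0$ whenever (d) is solvable with $\omega\ne0$. We may take $G$ squarefree and not divisible by $\omega$. Let $\Gamma\not\equiv0$ be the product of $\Gamma_0$ with the leading coefficient, the constant coefficient and the discriminant of $G$ as a polynomial in $\omega$ (the discriminant being $1$ in degree zero). Let $\mathsf d\le\nu^C$ bound the degrees of $\Gamma$ and $G$.

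Choose $c$ which maximizes $|\Gamma(c,\overline c)|$ on the real cube $|{\rm Re}\,c_{il}|,|{\rm Im}\,c_{il}|\le1$. The maximum is positive. Bernstein's inequality:
\[
|P(x)|\le\big|x+\sqrt{x^2-1}\big|^{\deg P}\max_{[-1,1]}|P|,
\]
applied in each variable, bounds $|\Gamma|$ by $C|\Gamma(c,\overline c)|$ on the complex $\mathsf d^{-2}$-neighborhood of the cube. By Schwarz's lemma, $\Gamma$ has no zero in the complex ball of radius $\eta:=C^{-1}\mathsf d^{-2}$ about $(c,\overline c)$.

On this ball the roots $\omega$ of $G$ are holomorphic functions without zeros, and there are at most $\mathsf d$ of them. On a complex line, such a root takes all but finitely many values at most $\mathsf d$ times. So the image of $\log\omega$ along that line contains no disc of radius $4\mathsf d$. By Bloch's theorem, $\log\omega$ has Lipschitz constant $\le C\mathsf d/\eta$ on the ball of radius $\eta/2$.

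{\it Step 3: the polyhedron.} Put $y_i:=B^i\varphi_i$, where $B:=C'\mathsf d^2/\eta$ and $C'$ is a large constant. We have:
\[
\eta\,\mathsf g^D\le\max_i|\varphi_i|\le2L\,\mathsf g^D.
\]
Indeed, if the first inequality failed at $Z$, a change smaller than $\eta$ in one column of $c$ would make $Z$ a solution of (a) with $j=0$. Since $B$ and $1/\eta$ grow polynomially in $\nu$, it follows that $\mathsf y/\mathsf g\to1$ uniformly as $\nu\to\infty$. So for large $\nu$, (A4) holds for all $s\ge s_0$.

Let $Z\in T_I$ with $\sharp I<N$, and let $i\le\sharp I+1$ be the least index outside $I$. Then $|\varphi_{i'}(Z)|\le|\varphi_i(Z)|/B$ for $i'>i$. Subtracting multiples of the $i$-th row of $c$ from the later rows, we achieve $\varphi_{>i}(Z)=0$. This moves $c$ by at most $2/B<\eta/2$, and changes neither $\varphi_i$ nor $\det d\varphi$. Since (b) and (a) remain unsolvable and $V_N\subset\{0\}$, we get (A1) and (A2).

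Suppose next that $\delta_\lambda Z'\in S(Z)$, where $Z'\in T_{I'}$, $\lambda>0$ and $\sharp I+\sharp I'\le d-1$. Apply the same operation to $c'=\overline c$ at $\zeta=\delta_\lambda\overline{Z'}$, with the least index $j$ outside $I'$. As (c) is unsolvable, $i+j=d+1$. This is impossible if $\sharp I+\sharp I'\le d-2$. Otherwise we obtain a solution of (d) with $|\omega|=\lambda^DB^{i-j}$, at a parameter within $2/B$ of $(c,\overline c)$. Hence $D\log\lambda$ lies in a fixed union of at most $d\,\mathsf d$ intervals of length $\le C\mathsf d/(\eta B)$. For large $C'$ their total length is less than $\log(1/s_0)$. So some $s\in(s_0,1)$ satisfies (A3).
\end{proof}

\subsection{Division with bounds}

We fix one adapted pair for each $(p,E)$. By (A1), $y$ makes $T$ a finite covering of the unit torus, and we lift the Haar measure to $T$. Let $\|a\|_T$ be the $L^2$-norm of $a\in R$, and put:
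\[
\|F\|_s^2:=\int_{T\times T}|F(Z,\delta_s\overline{Z'})|^2,\qquad \|F\|^2:=\|F\|_s^2+\|F^*\|_s^2.
\]
On real vectors, $\|F\|^2=2\langle F,F\rangle$. The ring $R$ is free over $\C[y]$, with a finite homogeneous basis $(\beta_\sigma)$. By (A1), the values of this basis on a fiber of $y$ over the torus form an invertible matrix. By compactness:
\begin{equation}\label{l2}
\Big\|\sum c_{\alpha\sigma}\,y^\alpha\beta_\sigma\Big\|_T^2\asymp\sum|c_{\alpha\sigma}|^2.
\end{equation}
The same holds on $T\times T$ for the product basis. So these are norms, and the Cauchy--Schwarz inequality gives two estimates.
\begin{itemize}
\item[(N1)] On a compact subset of $\{\mathsf y<s\}$, any fixed derivative of $a\in R$ is bounded by $C\|a\circ\delta_s\|_T$.
\item[(N2)] If $F(Z,\zeta)$ has weight $l$, then $|F|\le C(1+l)^N\|F\|_s$ on $\{\mathsf y(Z)\le1,\ \mathsf y(\overline\zeta)\le s\}$.
\end{itemize}
Choose $e_i\in\widetilde E_{\kappa_i}$, $1\le i\le J$, whose classes generate $E$.

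\begin{Proposition}\label{prop-div}
There is a constant $C$ with the following properties.
\begin{itemize}
\item[$1.$] Every $e\in E_k$ is the class of some $\sum a_ie_i$, with $a_i\in R$ of weight $k-\kappa_i$ and $\|a_i\|_T\le C\|\iota(e)\|_T$.
\item[$2.$] Every homogeneous polynomial $F\in(p)$ equals $\sum b_jp^j$, with homogeneous $b_j$ and $\|b_j\|\le C\|F\|$.
\end{itemize}
\end{Proposition}

\begin{proof}
We treat both items together. In the first, put $\mathsf R:=R$, $\mathcal F:=\mathcal F_0$ and $x:=y$. In the second, put $\mathsf R:=\C[Z,\zeta]$, $\mathcal F:=\C[\cQ]$ and $x:=(y(Z),\overline y(\zeta))$. In both cases $\mathsf R$ is free over $\C[x]$, with the above basis, which we again call $(\beta_\sigma)$. For a positive function $\mathsf w$ of the exponents, let $\cH_{\mathsf w}$ be the completion of $\mathsf R$ in which the $x^\alpha\beta_\sigma$ are orthogonal of norm $\mathsf w(\alpha)$. In the first item we take $\mathsf w=1$. In the second we use:
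\[
\mathsf w_1(\alpha,\alpha'):=s^{D\sum\alpha'_i},\qquad \mathsf w_2(\alpha,\alpha'):=s^{D\sum\alpha_i},
\]
their maximum $\mathsf w_+$ and their minimum $\mathsf w_-$. The norm of $\cH_{\mathsf w_+}$ is equivalent to $\|\cdot\|$. The ring $\mathsf R$ acts on all these spaces by polynomial matrices in $x$, hence by bounded operators.

{\it Step 1: a homological criterion.} For a Banach $\mathsf R$-module $\cH$, let $\cH^\flat$ be the module of all sequences in $\cH$ modulo the bounded ones. By the open mapping theorem, $\cH\mapsto\cH^\flat$ preserves exact sequences. If $\Tor_1(\mathcal F,\cH^\flat)=0$, then $\mathcal F\otimes\ell^\infty(\cH)\to\mathcal F\otimes\cH^{\mathbb N}$ is injective. In other words, each bounded sequence in the range of a presentation matrix of $\mathcal F$ has a bounded sequence of preimages. So preimages can be chosen with a uniform bound. Passing to homogeneous components, we see that it suffices to prove $\Tor_1(\mathcal F,\cH_{\mathsf w}^\flat)=0$, for $\mathsf w=1$ and $\mathsf w=\mathsf w_+$ respectively.

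{\it Step 2: a resolution along the faces.} Take the tensor product of the complexes $\C[x_i^{\pm1}]\to\C[x_i^{\pm1}]/\C[x_i]$, and tensor it with $\mathsf R$ over $\C[x]$. This is a resolution of $\mathsf R$. Its summand indexed by a set $I$ has as a basis the $x^\alpha\beta_\sigma$ with integer exponents and $\alpha_i<0$ for $i\in I$. The augmented complex is a direct sum, over the monomials, of exact complexes of finitely many types. So it stays exact after completion:
\[
0\to\cH_{\mathsf w}\to\cH^\emptyset_{\mathsf w}\to\bigoplus_{\sharp I=1}\cH^I_{\mathsf w}\to\bigoplus_{\sharp I=2}\cH^I_{\mathsf w}\to\cdots\to0.
\]
By dimension shifting, $\Tor_j(\mathcal F,\cH_{\mathsf w}^\flat)=0$ provided that:
\begin{equation}\label{tor}
\Tor_{j+\sharp I}\big(\mathcal F,(\cH^I_{\mathsf w})^\flat\big)=0\quad\text{for all }I.
\end{equation}
Consider the commutative Banach algebra of operators on $\cH_{\mathsf w}^I$ generated by $\mathsf R$ and the $x_i^{-1}$, $i\notin I$. On $\mathsf R$, each of its characters is the evaluation at a point where $x_i\ne0$ for $i\notin I$ and:
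\begin{equation}\label{spec}
|x^\gamma|\le\sup_\alpha\frac{\mathsf w(\alpha+\gamma)}{\mathsf w(\alpha)}\qquad\text{whenever $\gamma_i\ge0$ for }i\in I.
\end{equation}
An ideal of $\mathsf R$ with no zero among these points generates the unit ideal of the Banach algebra. This algebra acts on the Tor module in \eqref{tor}. If the ideal also annihilates that module, the module is zero.

{\it Step 3: the first item.} For $\mathsf w=1$, the points \eqref{spec} lie in $T_I$. So \eqref{tor} with $j=1$ follows from \eqref{ann} and (A2) if $\sharp I<N$, and from $\Tor_{N+1}=0$ if $\sharp I=N$.

{\it Step 4: the second item.} Now $(p)$ annihilates all the Tor modules, and these vanish in degrees $>d$. The index sets are pairs $(I,I')$. For $\mathsf w_1$, the points \eqref{spec} satisfy $Z\in T_I$ and $\overline\zeta\in\delta_sT_{I'}$. By (A3), they miss $\cQ$ if $1+\sharp I+\sharp I'\le d$. Thus $\Tor_1(\mathcal F,\cH_{\mathsf w_1}^\flat)=0$, and the same holds for $\mathsf w_2$ by symmetry.

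For $\mathsf w_-$ and $2+\sharp I+\sharp I'\le d$, apply \eqref{spec} to quotients of two components of $y$, or of $\overline y$. It shows that $Z$ and $\overline\zeta$ lie in positive dilates of $T_I$ and $T_{I'}$. By (A3) and homogeneity, these points miss $\cQ$. Thus $\Tor_2(\mathcal F,\cH_{\mathsf w_-}^\flat)=0$. The exact sequence:
\[
0\to\cH_{\mathsf w_+}\to\cH_{\mathsf w_1}\oplus\cH_{\mathsf w_2}\to\cH_{\mathsf w_-}\to0
\]
now gives $\Tor_1(\mathcal F,\cH_{\mathsf w_+}^\flat)=0$.
\end{proof}

\section{Normal form construction}\label{sec-NF}

\subsection{The linearized equation}

Let $\mathcal A_k$ be the real vector space of pairs $\xi=(a,b)$, where $a_i\in R$ has weight $k-\kappa_i$ and $b$ is a real matrix of order $k$. We define a surjection $\Lambda:\mathcal A_k\to W_k'$ by:
\[
\Lambda\xi:=\sum_ia_ie_i+\Big(\sum_ia_ie_i\Big)^*+b\,p.
\]

\begin{Lemma}\label{lem-lin}
There are $k_0$ and $C$ such that for $k\ge k_0$:
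\begin{itemize}
\item[$1.$] the map $e\mapsto e+e^*$ from $E_k$ to $\C[\cQ]^d$ is injective;
\item[$2.$] every $\Phi\in W'_k$ equals $\Lambda\xi$ for some $\xi\in\mathcal A_k$ with $\|\xi\|\le C\|\Phi\|$.
\end{itemize}
Moreover, $W_k=W_k'$ for all but finitely many $k$.
\end{Lemma}

\begin{proof}
Let $Z\in T$. Since $Z\notin\Sigma$, the points with $\mathcal W\ne0$ are dense in the fiber of $\cQ$ over $Z$. By (A4), one of them satisfies $\mathsf y(\overline\zeta)<s$. The projection is a submersion there, so this point extends to a local section. By compactness, over each $Z\in T$ we find such a point with $\overline\zeta$ in a fixed compact subset of $\{\mathsf y<s\}$ and with $|\mathcal W|$ bounded below. Apply \eqref{refl} and (N1) at this point, and integrate over $Z\in T$. This gives:
\begin{equation}\label{restr}
\|\iota(e)\|_T\le C\|F\|_s\qquad\text{for every representative $F$ of }e\in E.
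\end{equation}

Now let $e\in E_k$, and let $\Phi\in\mathcal V_k$ represent $e+e^*$. Take $F=\sum a_ie_i$ as in Proposition \ref{prop-div}. By homogeneity, $\|F^*\|_s\le Cs^k\|a\|_T$. Since $\Phi-F^*$ represents $e$, estimate \eqref{restr} yields:
\[
\|a\|_T\le C\|\iota(e)\|_T\le C\|\Phi\|_s+Cs^k\|a\|_T.
\]
For large $k$ the last term is absorbed, and $\|a\|_T\le C\|\Phi\|$. The case $\Phi=0$ is the first item. In general, $\Phi-F-F^*$ is real, has entries in $(p)$ and has norm $\le C\|\Phi\|$. By Proposition \ref{prop-div} it equals $bp$ with $\|b\|\le C\|\Phi\|$. Replacing $b$ by $(b+b^*)/2$ proves the second item.

Let $\mathcal E'\subset\mathcal E$ be the subspace of elements of order $\ge k_0$. It has finite codimension. If $F\in\mathcal E'$ has leading term $e$, then $F+F^*$ has leading term $e+e^*$, by the first item. For each $k$ with $W_k\ne W_k'$, choose an element of $\mathfrak g\rho$ with leading term in $W_k\setminus W_k'$. Its class modulo $(\rho)$ has order $k$, and its leading term is not of the form $e+e^*$ with $e\in E_k$. These classes are therefore linearly independent over $\mathbb R$ modulo $\{F+F^*:F\in\mathcal E'\}$. They lie in $\{F+F^*:F\in\mathcal E\}$, so they are finite in number.
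\end{proof}

\subsection{High orders}

Put $\kappa:=\max\kappa_i$. Let $K>\max(2\kappa,k_0)$ be any integer such that $W_k=W_k'$ for all $k\ge K$. These conditions involve only the orbit.

\begin{Proposition}\label{prop-tail}
If $\rho$ converges, there is a convergent $g\in\cG$, with $h$ and $u$ of order $\ge K-\kappa$, such that $g\rho=\rho+{\rm O}(K)$ and $(g\rho)_k\perp W_k$ for all $k\ge K$.
\end{Proposition}

\begin{proof}
Let $\mathcal B$ be the space of scalar series $F=\sum F_{(l)}$, with $F_{(l)}$ of weight $l$, such that:
\[
\|F\|_{\mathcal B}:=\sum_l(1+l)^N\|F_{(l)}\|<\infty.
\]
By (N2) its elements converge near the origin, and:
\[
\|F_{(l)}G_{(l')}\|\le C\big(1+\min(l,l')\big)^N\|F_{(l)}\|\,\|G_{(l')}\|.
\]
Hence $\|FG\|_{\mathcal B}\le C\|F\|_{\mathcal B}\|G\|_{\mathcal B}$. So $\mathcal B$ is a Banach algebra, on which $*$ is an isometry. Let $\mathcal A$ be the real Banach space of series $\xi=\sum_{k\ge K}\xi_k$, with $\xi_k\in\mathcal A_k$, whose entries lie in $\mathcal B$.

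On real $d$-vectors, let $\Pi$ act as zero in orders $k<K$ and as the orthogonal projection onto $W_k$ in orders $k\ge K$. Let $\mathcal R$ be $\Pi$ followed, order by order, by the preimage of least norm under $\Lambda$. It is linear. By Lemma \ref{lem-lin} it is bounded from the real vectors of $\mathcal B^d$ to $\mathcal A$, and:
\[
\Lambda\mathcal R=\Pi,\qquad \Pi\Lambda=\Lambda.
\]

For a series decomposed by orders, put $F^\varepsilon:=\sum\varepsilon^kF_k$, where $\varepsilon>0$. This rescaling is induced by $\delta_\varepsilon$ and is compatible with the action \eqref{action}. Choose polynomials $X_i(Z)={\rm O}(1)$ and $u_i={\rm O}(1)$ with:
\[
G_i:=\rho_ZX_i+u_i\rho=e_i+{\rm O}(\kappa_i+1).
\]
To $\xi=(a,b)\in\mathcal A$ we attach the element $g_\xi\in\cG$ given by:
\[
h:=\sum_i\varepsilon^{-\kappa_i}a_iX_i^\varepsilon,\qquad
u:=b+\sum_i\varepsilon^{-\kappa_i}\big(a_iu_i^\varepsilon+(a_iu_i^\varepsilon)^*\big).
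\]
Both $h$ and $u$ are ${\rm O}(K-\kappa)$ and have norm $\le C\varepsilon^{-\kappa}\|\xi\|_{\mathcal B}$. Taylor expansion gives:
\begin{equation}\label{taylor}
g_\xi\,\rho^\varepsilon=\rho^\varepsilon+\Lambda_\varepsilon\xi+\mathcal S_\varepsilon(\xi).
\end{equation}
Here $\mathcal S_\varepsilon$ collects the terms of degree $\ge2$ in $(h,\overline h,u)$, and $\Lambda_\varepsilon$ is obtained from $\Lambda$ by replacing $e_i$ with $\varepsilon^{-\kappa_i}G_i^\varepsilon$ and $p$ with $\rho^\varepsilon$. Since $\rho$ and the $G_i$ converge, we have for small $\varepsilon$:
\[
\|\Lambda_\varepsilon-\Lambda\|\le C\varepsilon,\qquad \|\mathcal R\rho^\varepsilon\|_{\mathcal B}\le C_1\varepsilon^K.
\]
As $\varepsilon\to0$, the series $\rho^\varepsilon$ tends to $p$ uniformly on every polydisc. So the map $(h,\overline h,u)\mapsto(I+u)\rho^\varepsilon(Z+h,\zeta+\overline h)$ is holomorphic for entries in the unit ball of $\mathcal B$, with second derivatives bounded uniformly for small $\varepsilon$. On the ball $\|\xi\|_{\mathcal B}\le2C_1\varepsilon^K$, the map $\mathcal S_\varepsilon$ therefore has Lipschitz constant $\le C\varepsilon^{K-2\kappa}$. For small $\varepsilon$, the map:
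\[
\xi\longmapsto-\mathcal R\big(\rho^\varepsilon+(\Lambda_\varepsilon-\Lambda)\xi+\mathcal S_\varepsilon(\xi)\big)
\]
has Lipschitz constant $\le1/2$ there and sends this ball into itself. Let $\xi$ be its fixed point. Applying $\Lambda$ to the fixed point equation and using \eqref{taylor}, we get $\Pi(g_\xi\rho^\varepsilon)=0$. Moreover, $\Lambda_\varepsilon\xi={\rm O}(K)$ and $\mathcal S_\varepsilon(\xi)={\rm O}(2K-2\kappa)$, so the orders $<K$ are unchanged. Rescaling by $1/\varepsilon$ gives the required $g$.
\end{proof}

\subsection{All orders}

Combining the low and the high orders, we arrive at the first item of Theorem \ref{main}, in a slightly stronger form.

\begin{Theorem}\label{th-conv}
Let $\rho$ be a convergent perturbation of a contracting model. Its orbit contains exactly one element of the form \eqref{NF}, and this element is reached by a convergent transformation. More generally, suppose that $\widehat g\in\cG$ satisfies $(\widehat g\rho)_k\perp W_k$ for all large $k$. Then $\widehat g\rho=g\rho$ for a convergent $g$ which agrees with $\widehat g$ to any prescribed order.
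\end{Theorem}

\begin{proof}
Normalize the orders $<K$ by the second item of Lemma \ref{lem-formal}, and the others by Proposition \ref{prop-tail}. If two normal forms differed first in order $k$, the difference would lie in $W_k\cap W_k^\perp=0$. For the last assertion, take $K$ large, truncate $\widehat g$ at order $K$ to a polynomial $g_1$, and apply Proposition \ref{prop-tail} to $g_1\rho$. The result agrees with $\widehat g\rho$ in orders $<K$, and both are orthogonal to $W_k$ for $k\ge K$. They coincide by the same uniqueness argument.
\end{proof}

\begin{proof}[Proof of the second item of Theorem \ref{main}]
Let $p$ be holomorphically nondegenerate. If $h$ has leading term $h_k$, then $\rho_Zh$ has the nonzero leading term $p_Zh_k$ modulo $(\rho)$. Hence $E$, and with it the inner product and $k_0$, depend only on $p$. Moreover, $W_k'$ is the part of order $k$ of $\mathfrak g\,p$. Applying successively exponentials of homogeneous elements of $\mathfrak g$ of orders $1,2,\dots$, we find a formal $\widehat g$ with $(\widehat g\rho)_k\perp W'_k$ for all $k$. By Lemma \ref{lem-lin} and Theorem \ref{th-conv}, any such $\widehat g$ is approximated to every order by convergent $g$ with $g\rho=\widehat g\rho$.

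It remains to show that $H$ is determined by its terms of order $<k_0$, for then it equals one of its convergent approximations. Let $\rho'$ and $\exp(\mathcal X)\rho'$ both lie in $p+\mathcal N$, where the field $h$ of $\mathcal X$ is ${\rm O}(k_0)$. Write $\mathcal X\rho'=F+F^*$ with $F=\rho'_Zh+\frac12u\rho'$. Suppose that $\mathcal X\rho'\neq0$, with leading term of order $k$. By the first item of Lemma \ref{lem-lin}, this term is, modulo $(p)$, either zero or $e+e^*$, where $e$ is the leading term of $F$ modulo $(\rho')$. So it lies in $W_k'$. It is also orthogonal to $W_k'$, a contradiction. Hence $\mathcal X\rho'=0$. The same item now gives $F\equiv0$ modulo $(\rho')$, and therefore $h=0$.
\end{proof}

The last paragraph uses only the injectivity in Lemma \ref{lem-lin}. For jet determination, $k_0$ may thus be any positive integer larger than the orders of all homogeneous infinitesimal automorphisms of the model.

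\begin{Corollary}\label{cor-formal}
Let $\rho$ be a convergent perturbation of a contracting model. Every convergent real system $\rho'$ which is formally equivalent to $\rho$ is biholomorphically equivalent to it.
\end{Corollary}

\begin{proof}
Apply to $\rho'$ a high order truncation of a formal equivalence from $\rho'$ to $\rho$. The result is a convergent element of the $\cG$-orbit of $\rho$. Both it and $\rho$ are taken to the same normal form by convergent transformations.
\end{proof}

\section{Branch $1$: $\dim S(0)=n$}\label{sec-b1}

A {\it chain} of length $l$ is a sequence $0=Z^0,Z^1,\dots,Z^l$ with $Z^i\in S(Z^{i-1})$. After conjugating $Z^{l-1},Z^{l-3},\dots$, the chains form an algebraic set $\mathcal C_l$.

\begin{Definition}\label{def-type}
A model is of {\sl finite type} if $\dim S(0)=n$ and, for some $l$, the map $Z^l:\mathcal C_l\to\C^N$ is dominant on every irreducible component.
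\end{Definition}

Assume this. By Noether normalization, there are homogeneous polynomials $\chi=(\chi_1,\dots,\chi_n)$ whose only common zero on $S(0)$ is the origin. The homogeneous map $(Z',\zeta)\mapsto(\chi(Z'),\zeta)$ from $\cQ$ to $\C^{n+N}$ is then finite, and hence onto and open. So the projections of $\cQ$ to $\C^N$ are open. Moreover, every $S(Z)$ has pure dimension $n$, and $\chi$ maps it onto $\C^n$ with finite fibers. We put $|Z|:=\max|Z_i|^{1/[Z_i]}$, which is a gauge.

\begin{Lemma}\label{lem-flag}
There are cones $\{0\}=Y_0\subset Y_1\subset\dots\subset Y_m=\C^N$ and a constant $C$ such that, for $j\ge1$ and $Z\in Y_j$, there is $Z'\in S(Z)\cap Y_{j-1}$ with $|Z'|\le C|Z|$.
\end{Lemma}

\begin{proof}
{\it Step 1.} Let $Y\subset\C^N$ be a proper algebraic set. We claim that there are finite sets $\mathcal Z_0=\{0\}$ and $\mathcal Z_1,\dots,\mathcal Z_l\subset\C^N\setminus\{0\}$ such that $\mathcal Z_l\cap Y=\emptyset$, and such that $\mathcal Z_{i+1}$ meets every irreducible component of $S(Z)$ for each $Z\in\mathcal Z_i$.

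Call a chain of length $l$ bad if it ends in $Y$. Call a shorter chain bad if its bad extensions by one point form a set of dimension $n$. By Definition \ref{def-type} and descending induction, the bad chains of length $i$ form a constructible set of dimension $<in$. So the chain of length $0$ is not bad. A chain of length $<l$ which is not bad and ends at $Z$ has an extension which is not bad by a nonzero point of each component of $S(Z)$. The claim follows.

{\it Step 2.} Give $t\in\C^e$ weight one. Call a cone $X\subset\C^e\times\C^N$ a {\it family of rank $e$} if it projects onto $\C^e$ and meets $\{t=0\}$ and $\{Z=0\}$ only at the origin. Both projections of $X$ are then finite. Its image $Y(X)\subset\C^N$ is a cone of dimension $e$, and $|Z|\asymp|t|$ on $X$.

Let $e'\in\{e,e+1\}$, and write $t'$ for the first $e$ coordinates of $t\in\C^{e'}$. Given forms $\ell_i(t)$ whose degrees are the weights of the $\chi_i$, put:
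\[
X':=\{(t,Z'):\ \chi(Z')=\ell(t),\ \ Z'\in S(Z)\text{ for some }(\overline{t'},Z)\in X\}.
\]
This is the image of a cone under a finite projection, and so it is a cone. It projects onto $\C^{e'}$, with only the origin over $t=0$. For $Z'\in\C^N$ consider the algebraic set:
\[
B(Z'):=\{t'\in\C^e:\ (\overline{t'},Z)\in X\text{ for some }Z\in S(Z')\}.
\]
Its dimension is $\dim(Y(X)\cap S(Z'))\le n$. We have $(t,Z')\in X'$ exactly when $t'\in B(Z')$ and $\ell(t)=\chi(Z')$.

Prescribing the value of $\ell$ at a point $t\ne0$ imposes $n$ independent conditions on $\ell$. Hence, away from $t=0$, a generic $\ell$ omits a given value on a given set of dimension $<n$, and omits the value $0$ on a given cone of dimension $\le n$. For generic $\ell$ we conclude the following.
\begin{itemize}
\item[(i)] If $e'=e$, then $X'$ is a family. If $Y(X)$ misses $\mathcal Z_{i+1}$, where $i\ge1$, then $Y(X')$ misses $\mathcal Z_i$, because $\dim B(Z')<n$ for $Z'\in\mathcal Z_i$.
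\item[(ii)] If $e'=e+1$ and $Y(X)$ misses $\mathcal Z_1$, then $X'$ is a family, because $B(0)\times\C$ is a cone of dimension $\le n$.
\end{itemize}

{\it Step 3.} Given a family $X$ of rank $e<N$, apply Step 1 to $Y(X)$. Using (i) $l-1$ times and then (ii), we reach a family of rank $e+1$. Starting from $X_0=\{0\}$, we thus obtain families $X_0,\dots,X_m$, each constructed from the previous one, with $Y(X_m)=\C^N$. Put $Y_j:=\bigcup_{i\le j}Y(X_i)$. The required estimate follows from $|Z|\asymp|t|$ on each $X_i$.
\end{proof}

\begin{Theorem}\label{th-contr}
Every model of finite type is contracting.
\end{Theorem}

\begin{proof}
Choose functions $q_j\le|Z|$ with zero sets $Y_j$, each of the form $\max_l|g_l|^{1/D}$ with $g_l$ homogeneous of weight $D$. We take $q_0=|Z|$ and $q_m=0$. With the constant of Lemma \ref{lem-flag}, put $C':=C+1$, $A:=2^{m+1}C'$ and $\epsilon_0:=1$.

We choose rational numbers $0<\epsilon_j<1/m$, $1\le j\le m$, successively. Consider the set of $Z$ with $|Z|=1$ for which some $Z'\in S(Z)$ satisfies:
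\begin{equation}\label{near}
|Z'|<C',\qquad q_{j-1}(Z')^{\epsilon_{j-1}}<A^{-m}.
\end{equation}
It is open in $\{|Z|=1\}$, since the projections of $\cQ$ are open. It contains $Y_j\cap\{|Z|=1\}$ by Lemma \ref{lem-flag}. So we can take $\epsilon_j$ so small that it contains $\{|Z|=1,\ q_j^{\epsilon_j}\le1/2\}$. Now put:
\[
\mathsf g(Z):=\max_{1\le j\le m}\ A^j\,|Z|\prod_{0\le i<j}\Big(\frac{q_i(Z)}{|Z|}\Big)^{\epsilon_i}.
\]
Each term is a multiple of a geometric mean, with rational exponents, of $|Z|$ and the $q_i$. Also $\mathsf g\ge A|Z|$. Thus $\mathsf g$ is a gauge.

Let $|Z|=1$, and let $j\ge1$ be the least index with $q_j(Z)^{\epsilon_j}\le1/2$. Then $\mathsf g(Z)\ge2^{-m}A^j$. Take $Z'$ as in \eqref{near}. In $\mathsf g(Z')$, the terms of index $<j$ are at most $A^{j-1}C'$. The others are at most $A^m|Z'|^{1-\epsilon_{j-1}}q_{j-1}(Z')^{\epsilon_{j-1}}\le C'$. Hence $\mathsf g(Z')\le A^{j-1}C'\le\frac12\mathsf g(Z)$. The general case follows by dilation.
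\end{proof}

\subsection{Branch 1-1: generic submanifolds}

Let $M\subset\C^N$ be a real-analytic generic submanifold of codimension $d\geq1$ which is of finite type at $0$ in the sense of Bloom and Graham. We use two classical facts. First, there are coordinates $(z,w)\in\C^n\times\C^d$, of weights $[z_i]=1$ and $[w_j]=m_j\ge2$, in which $M$ is defined by a perturbation of:
\[
p={\rm Im}\,w-P(z,\overline z,{\rm Re}\,w).
\]
Here $P^j$ is homogeneous of weight $m_j$ without linear terms, and $Q:=\{p=0\}$ is again of finite type (\cite{BG}, \cite[\S4.5]{BER}). Second, parametrize the chains of length $l$ of a generic submanifold by the alternately conjugated $z$-coordinates of their points. Then finite type is equivalent to the resulting {\it Segre map} $v=Z^l$ having generic rank $N$ for large $l$ \cite[\S10.5]{BER}.

The variety $\cQ$ and its Segre varieties are graphs of polynomial maps, and $\mathcal C_l\simeq\C^{ln}$. So $p$ is a model of finite type in our sense. We fix one such $p$ in each class of these models under homogeneous polynomial isomorphisms. By a normal form of $M$ we mean a system \eqref{NF} which defines a germ formally equivalent to $M$.

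\begin{Theorem}\label{th-generic}
Every real-analytic generic submanifold $M$ of finite type has normal forms. They all converge and are reached by biholomorphisms. They are indexed, possibly with repetitions, by the finite dimensional group of homogeneous automorphisms of $Q$. Two such germs are biholomorphically equivalent if and only if they have a common normal form.
\end{Theorem}

\begin{proof}
Let $\rho$ define $M$, and let $H_0$ be a homogeneous automorphism of $Q$. There is a real homogeneous invertible matrix $U_0$ such that $U_0\,\rho(H_0,\overline H_0)$ is a perturbation of $p$. By Theorems \ref{th-conv} and \ref{th-contr}, its orbit contains one normal form, which is reached by a convergent transformation.

We show that every normal form $\rho'$ of $M$ arises in this way. The lowest order terms of the components of the Segre map $v$ of $M$ form the dominant Segre map of $Q$. Hence the weighted order of a series $a(Z)$ equals the ordinary order of $a\circ v$, and the latter is invariant under formal equivalences. So a formal equivalence $H$ from $\{\rho'=0\}$ to $M$ preserves weighted orders. Consequently $H=H_0\circ({\rm id}+{\rm O}(1))$, where $H_0$ is a homogeneous isomorphism of the models. The models then coincide, by our choice of representatives. Finally, two perturbations of $p$ which generate the same ideal differ by a real factor $I+{\rm O}(1)$, as noted in Section \ref{sec-formal}. Thus $\rho'$ lies in the orbit attached to $H_0$. The last assertion follows.
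\end{proof}

The theorem covers germs with infinite dimensional symmetry, such as ${\rm Im}\,w=\|f(z)\|^2$ for any nonzero holomorphic map germ $f$, with $f(0)=0$, of generic rank $<n$. At the other extreme, the cubic model of \cite{Sab20} is holomorphically nondegenerate and has no infinitesimal automorphism of positive order. The second item of Theorem \ref{main} then gives one linear space $\mathcal N$ for all five dimensional totally nondegenerate submanifolds of $\C^4$, including those of Branch 3-2, which were left aside there. The normalizing map is unique once its homogeneous part is fixed.

\begin{Remark}
For a hypersurface of type $m$ in $\C^2$ the construction is explicit. Here $p={\rm Im}\,w-P(z,\overline z)$, where $P\ne0$ has degree $m$ and no harmonic terms. Choose $0<s<1$ such that $P(z,\overline{z'})\ne0$ for $|z|=1$ and $|z'|=s$. Take $y=(z^m,w/\epsilon)$ with $\epsilon>0$ small. Then (A1) and (A3) are clear. Condition (A2) holds because $V_1$ is a finite union of orbits of the dilations. Condition (A4) holds because, for $(z,w)\in T$, the equation $2iP(z,\overline{z'})=w$ has a small solution $z'$. So one obtains a convergent normal form by declaring the monomials $z^aw^b\overline z^c\overline w^e$ orthogonal, with norms $\epsilon^{b+e}s^{c+me}$.
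\end{Remark}

\subsection{Branch 1-2: singular and CR singular points}

Let $p$ be a real homogeneous system such that $p(Z,0)$ generates a prime ideal of height $d<N$. Then $p$ is a model. Indeed, the domain $R/(p(Z,0))$ is the associated graded ring of each $R/(p(Z,\zeta^0))$. It is also the quotient of the graded ring $\C[Z,\zeta]/(p)$ by the regular sequence $\zeta$. So all these rings are domains. The maps $\mathcal C_{l+1}\to\mathcal C_l$ are open with irreducible fibers, and hence every $\mathcal C_l$ is irreducible.

\begin{Corollary}
Theorem \ref{main} and Corollary \ref{cor-formal} apply to the following sets.
\begin{itemize}
\item[$1.$] Every hypersurface $\{\rho=0\}$ in $\C^N$, $N\geq2$, singular or not, such that the lowest weight part $p$ of $\rho$ is not pluriharmonic and $p(Z,0)$ is irreducible.
\item[$2.$] Every CR singular submanifold:
\[
w=\sum_{j=1}^{N-1}\overline z_j^{\,2}+z^tA\overline z+(\text{terms of degree $\ge3$ in }z,\overline z),\qquad N\ge4,
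\]
such that the rows $z^tA$ and $z^t\overline A^{\,t}$ are linearly independent for some $z$.
\end{itemize}
\end{Corollary}

\begin{proof}
In both cases the preceding remark applies, with $[z]=1$ and $[w]=2$ in the second. We show that $Z^2$ is dominant on $\mathcal C_2$.

In the first case, put $f:=p(Z,0)$. If $Z^2$ is not dominant, the closure of its image is irreducible and contains $S(0)$, so it equals $S(0)$. By dimension, $\mathcal C_2$ is then the product of $S(0)$ and its conjugate. Thus $p\in(f(Z),\overline f(\zeta))$. Comparing weights gives $p=f+\overline f$, which is excluded.

In the second case, $\mathcal C_2$ is given by the equations:
\[
\sum\eta_j^2=0,\qquad z^tA\eta=w,\qquad z^t\overline A^{\,t}\eta=-\sum z_j^2,
\]
where $Z^1=(\overline\eta,0)$ and $Z^2=(z,w)$. The quadric cone in $\eta$ is irreducible and lies in no hyperplane. For generic $z$, the two linear forms therefore map it onto a set containing the complement of finitely many lines through $0\in\C^2$. So the equations are solvable for generic $(z,w)$.
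\end{proof}

\section{Branch $2$: $\dim S(0)=N$}\label{sec-b2}

Now suppose that $p(Z,0)\equiv0$. Then $0\in S(Z)$ for every $Z$, so the model is contracting for any gauge. This completes the table of Theorem \ref{main} and gives

\begin{Theorem}
Every convergent perturbation of a model without pluriharmonic terms is brought to its complete normal form \eqref{NF} by a convergent transformation. In particular, this holds for every real-analytic hypersurface singularity:
\[
\sum_{j=1}^r\pm|Z_j|^2+(\text{terms of degree}\ge3)=0,\qquad 2\le r\le N.
\]
\end{Theorem}

\begin{proof}
Apply Theorem \ref{th-conv}. The quadric $\sum_{j\le r}\pm Z_j\zeta_j$ is irreducible and its generic Segre varieties are hyperplanes, so it is a model.
\end{proof}

These Hermitian cones are preserved by all maps $Z\mapsto a(Z)Z$ with $a(0)\neq0$. So even for these simplest singularities the model is holomorphically degenerate and has an infinite dimensional symmetry group, and the absence of a nondegeneracy hypothesis in Theorem \ref{th-conv} is essential.

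\end{document}
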